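# Erdős's isosceles set problem in almost all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite set in $\mathbb R^d$ is *isosceles* if every three of its points determine at most two distances. The maximum size of such a set, a problem going back to Erdős (1946), was known only for $d\le22$. We prove that it equals $\binom{d+1}2+1$ unless $d$ lies within a bounded distance of an odd square. The proof builds on the inertia argument of Petrov and Pohoata.

## 1. Introduction

Let $\operatorname{iso}(d)$ be the largest size of an isosceles set in $\mathbb R^d$. Erdős [7] asked for it in the plane and in space, and the general question is Erdős Problem #503. Let $g(d)$ be the largest size of a *two-distance set* in $\mathbb R^d$, that is, a set with at most two nonzero distances. Let $g^*(d)$ be the same maximum for sets lying on a sphere.

**Previous results.** The best general bounds were
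$$\binom{d+1}2+1\le \operatorname{iso}(d)\le\binom{d+2}2 .$$
The lower bound comes from the edge midpoints of a regular simplex together with its centre. The upper bound is due to Blokhuis [3]. Beyond these bounds, the following was known.

- The values of $\operatorname{iso}(d)$ for $d\le8$ follow from work of Kelly [7], Croft [5], Lisoněk [14], Ionin [9] and Kido [11].
- Glazyrin and Yu [8] proved $g^*(d)=\binom{d+1}2$ for $d\ge7$, unless $d+3$ is an odd square.
- Bu, Lee, Sheng, Tsai, Yi and Yu [4] recently determined $g(d)$ for $9\le d\le22$. They also settled the distance ratio $1:\sqrt2$ for all $d\ge9$.
- Yi [17] then determined $\operatorname{iso}(d)$ for $9\le d\le22$, and proved that $\operatorname{iso}(d)=\max\{g(d),\,g^*(d)+1,\,g^*(d-1)+3\}$ for $d\ge2$.

No value of $\operatorname{iso}(d)$ with $d\ge23$ was known. The obstacle was the non-spherical two-distance sets, for which the best general bound remained $\binom{d+2}2$ [2, 3, 16].

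**New results.**

**Theorem 1.** *There is an absolute constant $c$ such that*
$$\operatorname{iso}(d)=\binom{d+1}2+1$$
*for every $d$ outside the intervals $[a^2-3,\ a^2+c]$, $a=1,3,5,\dots$. In particular, the formula holds for all but $O(\sqrt n)$ dimensions $d\le n$.*

**Theorem 2.** *There is an absolute constant $c_0$ with the following property. Let $d\ge6$, and let $X\subset\mathbb R^d$ be a two-distance set with $|X|\ge\binom{d+1}2+2$. Then its squared distances are in ratio $(a-1):(a+1)$ for an odd integer $a$ with*
$$a^2-3\le d\le a^2+c_0 .$$

Some exceptions in Theorem 1 are necessary, since $\operatorname{iso}(22)=276$ and $\operatorname{iso}(23)\ge278$ [17]. More generally, a tight spherical 4-design in dimension $a^2-3$, together with its centre, would violate the formula. The classification of these designs is a long-standing open problem. We do not decide the exceptional dimensions, and we have not computed $c$.

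**Method.** Petrov and Pohoata [16] observe that a polynomial vanishing at the distances of $X$ gives a positive definite form on $\mathbb R^X$. Such a form cannot vanish on a nonzero subspace, and they exhibit a subspace on which it vanishes by imposing moment conditions. For two distances this takes $\binom{d+2}2$ conditions.

We impose only $\binom{d+1}2$ conditions. The form is then bounded above by $d+1$ squares, which measure the failure of $X$ to lie on a sphere. If $X$ has two extra points, a certain Gram matrix must have two eigenvalues at least $1-o(1)$ (Section 6). The estimates of Section 5 show that this is possible in only one limiting configuration, which Section 7 excludes.

Our use of Frobenius projections is in the spirit of Balla [1]. The last step is modelled on the Gauss equation and Simons' identity from submanifold geometry.

## 2. Quoted results and the deduction of Theorem 1

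**(Q1)** $g(d)\le\binom{d+2}2$ [2, 3, 16] and $g^*(d)\le d(d+3)/2$ [6]. If $d\ge7$ and $d+3$ is not an odd square, then $g^*(d)=\binom{d+1}2$ [8].

**(Q2)** [13] A two-distance set in $\mathbb R^d$ with more than $2d+3$ points has squared distances in ratio $(k-1):k$ for an integer $k\ge2$.

**(Q3)** [15] A set of unit vectors in $\mathbb R^d$ with pairwise inner products in $\{\alpha,\beta\}$, where $\alpha+\beta\ge0$, has at most $\binom{d+1}2$ elements.

**(Q4)** [10, Theorem 1.13] Fix $-1\le\beta<0\le\alpha<1$ such that $\lambda=\frac{1-\alpha}{\alpha-\beta}$ is an integer and $p=\lfloor-\alpha/\beta\rfloor+1\ge2$. A set of unit vectors in $\mathbb R^d$ with pairwise inner products in $\{\alpha,\beta\}$ has at most $\frac{p(\lambda+1)}{2\lambda}d+O_{\alpha,\beta}(1)$ elements.

**(Q5)** [12] A graph with least eigenvalue below $-2$ has an induced subgraph on at most 10 vertices with the same property.

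**(Q6)** [3, 9]; see also [17, §2]. Every isosceles set in $\mathbb R^d$ has a partition into two-distance sets $X_1,\dots,X_t$ whose affine dimensions $d_i$ satisfy $\sum d_i\le d$. For $i<t$, the set $X_i$ is spherical and $d_i\ge1$.

*Proof of Theorem 1 from Theorem 2.* Take $c=\max(c_0+1,7)$, and let $d$ lie outside the intervals. Then $d\ge9$, and Theorem 2 gives
$$g(d)\le\tbinom{d+1}2+1,\qquad g(d-1)\le\tbinom d2+1 .$$
Decompose an isosceles set $X$ as in (Q6) and use (Q1).

- If all $d_i\le d-2$, then $|X|\le1+\sum d_i(d_i+3)/2\le\binom d2+5$ by convexity.
- If some $d_i=d-1$, the other parts contain at most 3 points, so $|X|\le\binom d2+4$.
- If some $d_i=d$, then $|X|\le\max\{g(d),g^*(d)+1\}$.

In each case $|X|\le\binom{d+1}2+1$. ∎

The rest of the paper proves Theorem 2.

## 3. Exact identities

After deleting points, assume $N=|X|=\binom{d+1}2+2$. By (Q1), $X$ affinely spans $\mathbb R^d$. Put $a=2k-1$, with $k$ from (Q2). Scale $X$ so that its squared distances are $2(A\pm B)$, where
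$$A=aB,\qquad A^2-B^2=2N .$$
Put the centroid at the origin. Write $\mathbb E$ for the average over $X$, and give $\mathbb R^X$ the inner product $\langle f,f'\rangle=\mathbb E ff'$.

Define a number $h$ and a function $\phi$ by
$$|x|^2=A+h+2\phi(x),\qquad \mathbb E\phi=0 .$$
Then the kernel $G(x,y)=A-\frac12|x-y|^2$ satisfies
$$G(x,y)=x\cdot y-h-\phi(x)-\phi(y),\qquad G(x,y)^2=B^2+2N\delta_{xy}.\tag{1}$$

**Notation.** For matrices, $\langle Y,Z\rangle=\operatorname{tr}Y^{\mathsf T}Z$. We write $\|Z\|$ for the Frobenius norm, $\|Z\|_{\rm op}$ for the operator norm, and $Z^\circ$ for the traceless part. Let $\mathrm{Sym}$ be the space of symmetric $d\times d$ matrices, and put $u\odot v=\frac12(uv^{\mathsf T}+vu^{\mathsf T})$.

For $w\in\mathbb R^d$, $Z\in\mathrm{Sym}$ and $f\in\mathbb R^X$, set
$$\ell_w(x)=w\cdot x,\qquad \widehat Z(x)=x^{\mathsf T}Zx,\qquad m_f=\mathbb E[fx],\qquad M_f=\mathbb E[fxx^{\mathsf T}].$$
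We abbreviate
$$\Sigma=M_1,\qquad S=M_\phi,\qquad m=m_\phi,\qquad q=\mathbb E\phi^2,\qquad C_w=M_{\ell_w}.$$

Choose orthonormal coordinates with $\Sigma=\operatorname{diag}(\sigma_i)$. All $\sigma_i$ are positive, and the functions $\xi_i=x_i/\sqrt{\sigma_i}$ are orthonormal. Write
$$\Sigma=sI+D,\qquad s=(A+h)/d,\qquad \operatorname{tr}D=0 .$$

The map $C:\mathbb R^d\to\mathrm{Sym}$, $w\mapsto C_w$, has adjoint $C^*Z=m_{\widehat Z}$. The matrix $C_i=C_{e_i}$ has entries $c_{ijl}=\mathbb E x_ix_jx_l$. These are symmetric in all three indices, so $C^*C=\sum_iC_i^2$.

**Consequences of (1).** Let $f,f'$ have mean zero. Averaging $f(x)f'(y)G(x,y)^2$ over $x$ and $y$ gives
$$\langle M_f,M_{f'}\rangle=2\langle f,f'\rangle+2h\,m_f\cdot m_{f'}+2m_f\cdot m_{\phi f'}+2m_{\phi f}\cdot m_{f'}-2\langle f,\phi\rangle\langle f',\phi\rangle.\tag{2}$$
This is the Petrov–Pohoata form written in terms of moments. For linear functions it gives
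$$C^*C=2\Sigma+2h\Sigma^2+2(\Sigma S+S\Sigma)-2mm^{\mathsf T},\qquad \|M_{\xi_i}\|^2\le2+2h\sigma_i+4S_{ii}.\tag{3}$$

Averaging $G(x,y)^2$ over $y$ gives $B^2+2=\widehat\Sigma-2\ell_m+(h+\phi)^2+q$. The mean and the mean-zero part of this identity are
$$B^2+2=(A+h)^2/d+\|D\|^2+h^2+2q,\tag{4}$$
$$\phi^2=q-2(h+s)\phi+2\ell_m-(\widehat D-\mathbb E\widehat D).\tag{5}$$

Let $L=\operatorname{span}(1,x_1,\dots,x_d,\phi)$, and let $\Pi$ be the orthogonal projection onto $L^\perp$. Put
$$\mathcal K=\{Z\in\mathrm{Sym}:\widehat Z\in L\},$$
and let $P$ be the orthogonal projection of $\mathrm{Sym}$ onto $\mathcal K$.

**Lemma 3.** *We have $\dim\mathcal K\le d$, and $\langle\Pi\widehat Z,\Pi\widehat{Z'}\rangle=2\langle Z,(1-P)Z'\rangle$ for all $Z,Z'\in\mathrm{Sym}$.*

*Proof.* By (2), the map $f\mapsto M_f/\sqrt2$ embeds $L^\perp$ isometrically in $\mathrm{Sym}$. Its adjoint is $Z\mapsto\Pi\widehat Z/\sqrt2$, which has kernel $\mathcal K$. So its image is $\mathcal K^\perp$, and the identity follows. Also $\dim\mathcal K=\binom{d+1}2-N+\dim L\le d$. ∎

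Let $f^\perp$ denote the component of $f$ orthogonal to the affine functions. Decomposing $f$ and using (2),
$$M_f=(\mathbb Ef)\Sigma+C_{\Sigma^{-1}m_f}+M_{f^\perp},\qquad \|M_{f^\perp}\|\le\sqrt2\,\|f^\perp\|.\tag{6}$$
Put $\eta=\phi^\perp/\|\phi^\perp\|$, or $\eta=0$ if $\phi^\perp=0$. Then $\|M_\eta\|^2\le2$. By (2), $M_\eta$ is orthogonal to $M_f$ for every $f\in L^\perp$, so $M_\eta\in\mathcal K$. Clearly $I\in\mathcal K$ as well.

Parseval's identity for $1,\xi_1,\dots,\xi_d,\eta$, together with Lemma 3, gives
$$\mathbb E\widehat Z\widehat{Z'}=\langle\Sigma,Z\rangle\langle\Sigma,Z'\rangle+(C^*Z)^{\mathsf T}\Sigma^{-1}C^*Z'+\langle M_\eta,Z\rangle\langle M_\eta,Z'\rangle+2\langle Z,(1-P)Z'\rangle.\tag{7}$$
The last two terms show that $\|\widehat Z^\perp\|\le2\|Z\|$.

Take $Z=e_i\odot e_l$ and $Z'=e_j\odot e_l$ in (7), and sum over $l$. This gives
$$M_{|x|^2}=sd\,\Sigma+2S=(d+1)I-2R+W,\tag{8}$$
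where
$$W=\Sigma^2+M_\eta^2+\sum_lC_l\Sigma^{-1}C_l,\qquad w^{\mathsf T}Rw=\sum_l\|P(w\odot e_l)\|^2 .$$
Both $W$ and $R$ are positive semidefinite, and $\operatorname{tr}R=\dim\mathcal K\le d$.

Finally, averaging $\ell_w(y)G(x,y)^2$ over $y$ shows that $\widehat{C_w}-2\phi\,\ell_{\Sigma w}\in L$. By Lemma 3,
$$\Pi\widehat{C_w}=2\Pi(\phi\,\ell_{\Sigma w}),\qquad \|(1-P)C_w\|^2\le2w^{\mathsf T}\Sigma M_{\phi^2}\Sigma w.\tag{9}$$

**The bound $d\ge a^2-3$.** By (4), $B^2+2\ge A^2/(d+1)$. Since $B^2=2N/(a^2-1)$, this is the relative bound
$$N(a^2-d-1)\le(d+1)(a^2-1),$$
which also appears in [4]. If $a^2\ge d+4$, it gives $N\le(d+1)(d+3)/3\le\binom{d+1}2$, a contradiction.

**The remaining task.** Suppose that no $c_0$ exists. Then there is a sequence of sets $X$ as above with $d-a^2\to\infty$. Passing to a subsequence, either $a$ is constant or $a\to\infty$. We derive a contradiction in both cases.

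All asymptotic notation refers to this sequence, and is uniform over points, indices and unit vectors. For matrices, $O(\cdot)$ and $o(\cdot)$ refer to the Frobenius norm unless marked "op". We freely discard finitely many terms of the sequence.

## 4. The case of constant $a$

In this section only, rescale so that the squared distances are $2(k-1)$ and $2k$. Join two points if they are at the shorter distance. Let $M$ be $kI$ plus the adjacency matrix, so that $|x-y|^2=2k-2M_{xy}$.

Put $\rho_0=k-\frac2{2k+1}$. A sphere of squared radius at most $\rho_0$ in $\mathbb R^d$ lies on a sphere of squared radius $\rho_0$ in $\mathbb R^{d+1}$. There (Q4) applies with $\lambda=k-1$ and $p=k$. We obtain:

$(\ast)$ *At most $\frac{k^2}{2(k-1)}d+O(1)$ points of $X$ lie on any sphere of squared radius at most $\rho_0$.*

Fix $r$ so large that, with $\rho=k+k/r$, both $(k-1)(1+1/r)\le\rho_0$ and $\rho-1/\rho\le\rho_0$.

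By Ramsey's theorem, there is $r'$ such that any $r'$ points of $X$ contain a regular simplex with $r$ vertices. The common neighbours of this simplex lie on a sphere about its centroid, of squared radius at most $(k-1)(1+1/r)$. By $(\ast)$, any $r'$ points therefore have $O(d)$ common neighbours. Hence $\sum_x\binom{\deg x}{r'}=O(dN^{r'})$, and the average degree is $o(N)$.

**Suppose $k\ge3$.** A random choice gives an independent set of $r$ points with $o(N)$ neighbours in total. Delete these points and their neighbours. The remaining set $X'$ has $N-o(N)$ points and lies on the sphere of squared radius $\rho$ about the centroid of the independent set.

With that centroid as origin, $x\cdot y=M_{xy}+k/r$ on $X'$. So $M'=M|_{X'}$ has rank at most $d+1$. The neighbours in $X'$ of any $x\in X'$ lie on a sphere of squared radius $\rho-(1+k/r)^2/\rho\le\rho_0$, so $(\ast)$ bounds their number. The inequality $(\operatorname{tr}M')^2\le(d+1)\operatorname{tr}M'^2$ now gives
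$$|X'|\le(1+o(1))\frac{d^2}{2(k-1)} .$$
This contradicts $|X'|\sim d^2/2$.

**Suppose $k=2$.** This case follows from [4], but here is a short direct argument. Put the centroid of $X$ at the origin. Let $\delta_x=\mathbb E_yM_{xy}$ and $\bar\delta=\mathbb E\delta_x=o(1)$. Then
$$x\cdot y=M_{xy}-\delta_x-\delta_y+\bar\delta .$$
Hence $\|\mathbb E yy^{\mathsf T}\|^2=\mathbb E_{x,y}(x\cdot y)^2=o(1)$. Since $|x|\le2$, we get $\mathbb E_y(x\cdot y)^2=o(1)$ for every $x$. Therefore
$$\delta_x(1-\delta_x)+2/N=\mathbb E_y(M_{xy}-\delta_x)^2=o(1).$$
If $\delta_x=1+o(1)$, then $|x|^2=o(1)$, so there is at most one such point. Delete it if it exists. On the remaining set $X'$ we have $x\cdot y=M_{xy}+o(1)$.

There are finitely many graphs on at most 10 vertices. So every principal submatrix of $M|_{X'}$ of order at most 10 is positive semidefinite. By (Q5), $M|_{X'}$ is a Gram matrix, and thus $X'$ lies on a sphere in $\mathbb R^d$. By $(\ast)$, its squared radius $t$ exceeds $8/5$. The two normalized inner products then have sum $2-3/t>0$, and (Q3) gives $N-1\le\binom{d+1}2$, a contradiction.

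## 5. Moment estimates when $a\to\infty$

We return to the normalization of Section 3. From now on $a\to\infty$ and $d-a^2\to\infty$.

We have $A=d(1+O(1/a))$, $B=O(d/a)$ and $B^2\ge d$. Also $|h+\phi(x)|=|\mathbb E_yG(x,y)|\le2B$. Therefore
$$|h|+\max|\phi|=O(d/a),\qquad |x|^2=d(1+O(1/a)),\qquad s=1+O(1/a).\tag{10}$$
The diagonal of (8) reads
$$(1+O(1/a))\,d\sigma_i=d+1-2R_{ii}+W_{ii}.\tag{11}$$
Call an index $i$ *small* if $\sigma_i<1/2$. A small index has $R_{ii}>d/5$, so there are at most four of them.

**Lemma 4.** *Let $x_V$ denote the projection of $x$ onto a subspace $V$ of dimension $r$, and let $\rho(x)=|x_V|^2$. Then*
$$\mathbb E\rho^2\le2r^2+O(d/\sqrt a)\,\mathbb E\rho .$$

*Proof.* Let $Y=\{x\in X:\rho(x)\ge d/\sqrt a\}$, and consider matrices indexed by $Y$. The matrix $[(x_V\cdot y_V)^2]$ has rank at most $r^2$. It is at most $[(x\cdot y)^2]$ in the semidefinite order, because $x_V\otimes x_V$ is an orthogonal projection of $x\otimes x$.

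By (1) and (10), $(x\cdot y)^2-2N\delta_{xy}$ is a sum of boundedly many kernels $\alpha(x)\cdot\beta(y)$ with $\max|\alpha|\max|\beta|=O(d^2/a)$. By Cauchy–Schwarz, the trace of such a kernel against any orthogonal projection is $O(|Y|d^2/a)$.

Taking traces against the projection onto the range of $[(x_V\cdot y_V)^2]$ gives
$$\sum_{x\in Y}\rho(x)^2\le2Nr^2+O(|Y|d^2/a).$$
Now use $|Y|\le N\sqrt a\,\mathbb E\rho/d$, and $\rho^2\le\rho d/\sqrt a$ outside $Y$. ∎

**Lemma 5.** $\|\Sigma\|_{\rm op}\le1+o(1)$.

*Proof.* We have
$$W_{ii}=\sigma_i^2+(M_\eta^2)_{ii}+\sum_{j,l}c_{ijl}^2/\sigma_l .$$
By (3) and (10), $\|M_{\xi_l}\|^2=O(1+\sigma_ld/a)$. So the terms with small $l$ contribute $O(d/a)$, even after summing over $i$. The other terms of the double sum contribute at most $2\sigma_i\|M_{\xi_i}\|^2$.

Thus (11) gives $\sigma_i\le1+O((1+\sigma_i^2)/a)$. Hence each $i$ satisfies either $\sigma_i\le1+O(1/a)$ or $\sigma_i=\Omega(a)$.

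Suppose the set $J$ of indices of the second kind is nonempty. Put
$$V=\operatorname{span}(e_i:i\in J),\qquad r=|J|,\qquad \rho=|x_V|^2,\qquad \tau=\mathbb E\rho=\sum_{i\in J}\sigma_i .$$
Then $\tau\to\infty$ and $r=o(\tau)$, so also $r=o(d)$. Summing (11) over $i\notin J$ gives $\operatorname{tr}\Sigma-\tau\ge(1-o(1))d$, so $\tau=o(d)$. Lemma 4 now gives
$$\mathbb E\rho^2=o(d\tau),\qquad \mathbb E\ell_w^4=o(d)\quad\text{for unit }w\perp V.\tag{12}$$

*Claim.* Let $Z=Z_i$ be $M_{\xi_i}$ with the rows and columns in $J$ replaced by zero. Then $\|Z\|^2=o(d)$.

By (10) and (12), $\|Z\|_{\rm op}^2=o(d)$ and $\operatorname{tr}Z=\mathbb E[\xi_i(2\phi-\rho)]=o(d)$. Let $z_j$ be the eigenvalues of $Z$, let $v_j$ be corresponding orthonormal eigenvectors, and put $y_j=v_j\cdot x$.

For $j<l$, Lemma 3 gives $\mathbb Ey_j^2y_l^2\ge1-p_{jl}$, where $p_{jl}=2\|P(v_j\odot v_l)\|^2$. Moreover $\sum_{j<l}p_{jl}\le d$. By Lagrange's identity,
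$$\mathbb E\big[|x|^2\widehat{Z^2}\big]-\mathbb E\widehat Z^{\,2}=\sum_{j<l}(z_j-z_l)^2\,\mathbb Ey_j^2y_l^2\ \ge\ d\|Z\|^2-(\operatorname{tr}Z)^2-4d\|Z\|_{\rm op}^2 .$$
The first term on the left is at most $(1+o(1))d\|Z\|^2$, since $Z$ is supported on $V^\perp$. Hence
$$\|Z\|^4=(\mathbb E\xi_i\widehat Z)^2\le\mathbb E\widehat Z^{\,2}\le o(d)\|Z\|^2+o(d^2),$$
which proves the claim.

Now split $\sum_{i\in J}\sum_{j,l}c_{ijl}^2/\sigma_l$ into four parts.

- The terms with $j\in J$ total at most $\mathbb E\rho^2$, by Bessel's inequality.
- The terms with $j\notin J$ and $l\in J$ also total at most $\mathbb E\rho^2$, since $\sigma_l\ge\sigma_j$.
- The terms with $l$ small total $O(d/a)$.
- The remaining terms total at most $2\sum_{i\in J}\sigma_i\|Z_i\|^2=o(d\tau)$.

Also $\sum_{i\in J}\sigma_i^2\le\tau^2=o(d\tau)$. So $\sum_{i\in J}W_{ii}=o(d\tau)$. Summing (11) over $J$ gives $(1+o(1))d\tau\le(d+1)r+o(d\tau)$, which contradicts $r=o(\tau)$. ∎

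**Proposition 6.**

(a) $h\to\infty$ *and* $h=o(d)$. *The quantities $q$, $\|S\|$ and $\sqrt h\,|m|$ are bounded.*

(b) $\|D\|=O(h^{-1/2})$, $\ \|D\|_{\rm op}=O(1/h)$, *and* $C^*C=2hs^2I+O_{\rm op}(1)$.

(c) $m_{\phi^2}=-2hm+O(1)$ *and* $M_{\phi^2}=q\Sigma-2hS+O(\sqrt h)$.

(d) $2(q-\tfrac12)^2+6h|m|^2+\|S\|^2=\tfrac12+o(1)$.

*Proof.* **Step 1: first bounds.** By Lemma 5, $|m_f|=O(\|f\|)$ for every $f$. In particular, $|m|^2=O(q)$. Identity (2) with $f=f'=\phi$ says
$$2q^2+\|S\|^2=2q+2h|m|^2+4m\cdot m_{\phi^2}.\tag{13}$$
The right side is $O(qd/a)$ by (10). So $q$ and $\|S\|$ are $O(d/a)$. Put $\Lambda=1+|h|+\|S\|$. Then $\Lambda=o(d)$, and $\|C^*C\|_{\rm op}=O(\Lambda)$ by (3).

**Step 2: a bound for $D$.** Let $\|\cdot\|_\bullet$ be either the Frobenius norm or the operator norm. The map $\Psi(Z)=\sum_lC_lZC_l$ satisfies $\Psi(I)=C^*C$ and
$$\|\Psi(Z)\|_\bullet\le\|C^*C\|_{\rm op}\|Z\|_\bullet\qquad(Z\in\mathrm{Sym}).$$
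For the operator norm this holds because $\Psi$ preserves the semidefinite order. For the Frobenius norm, apply Cauchy–Schwarz to $\langle Z',\Psi(Z)\rangle=\sum_l\langle C_lZ',ZC_l\rangle$.

If $l$ is not small, then $|\sigma_l^{-1}-s^{-1}|=O(|\sigma_l-s|)$. For each of the at most four small $l$, (3) gives
$$(\sigma_l^{-1}-s^{-1})\Psi(e_le_l^{\mathsf T})=(1-\sigma_l/s)M_{\xi_l}^2=O(\Lambda|\sigma_l-s|).$$
Hence $\|\Psi(\Sigma^{-1})-s^{-1}C^*C\|_\bullet=O(\Lambda\|D\|_\bullet)$. Using (3) and $\|(\Sigma^2)^\circ\|_\bullet=O(\|D\|_\bullet)$, we obtain
$$\|W^\circ\|_\bullet=O(\Lambda\|D\|_\bullet+1+q+\|S\|).$$
The traceless part of (8) is $sdD=(W-2R-2S)^\circ$. Since $\Lambda=o(d)$,
$$\|D\|_\bullet=O\big((1+q+\|S\|+\|R\|_\bullet)/d\big).\tag{14}$$
As $\|R\|\le\operatorname{tr}R\le d$, it follows that $\|D\|=O(1)$.

**Step 3: proof of (a).** By (5), $m_{\phi^2}=-2hm+2Dm-C^*D$. So (13) becomes
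$$2q^2+\|S\|^2+6h|m|^2=2q+8m^{\mathsf T}Dm-4m\cdot C^*D.\tag{15}$$

The trace of (3) gives $0\le2sd+2h\|\Sigma\|^2+4\langle\Sigma,S\rangle$. Here $\|\Sigma\|^2\sim d$ and $\langle\Sigma,S\rangle=2sq+\langle D,S\rangle=o(d)$. Hence $h\ge-2$.

Add $18|m|^2$ to both sides of (15), and use $|C^*D|=O(\sqrt\Lambda)$. This gives
$$2q^2+\|S\|^2+6(h+3)|m|^2=O\big(q+\sqrt{h+3}\,|m|+\sqrt{q\|S\|}\big).$$
So $t=q+\|S\|+\sqrt{h+3}\,|m|$ satisfies $t^2=O(t)$, and is therefore bounded. By (4),
$$d-a^2\le B^2(d-a^2)/d=B^2-A^2/d=O(1+h^2).$$
Thus $h\to\infty$. Together with (10), this proves (a).

**Step 4: proof of (b).** Let $V_0$ be spanned by the $e_i$ with $i$ not small. By (3), $\|C_w\|^2\ge h|w|^2/4$ on $V_0$. So the orthogonal projection $Q$ onto $C(V_0)$ has rank at least $d-4$ and satisfies $Q\preceq(4/h)CC^*$. By (9),
$$\operatorname{tr}((1-P)Q)\le\frac4h\sum_i\|(1-P)C_i\|^2\le\frac8h\,\mathbb E\big[\phi^2|\Sigma x|^2\big]=O(d/h).$$
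Since $\operatorname{tr}P\le d\le\operatorname{tr}Q+4$, also $\operatorname{tr}(P(1-Q))=O(d/h)$.

For a unit vector $w$, the map $w'\mapsto w\odot w'$ is a contraction. Therefore
$$w^{\mathsf T}Rw\le2\sum_l\|Q(w\odot e_l)\|^2+2\operatorname{tr}(P(1-Q))\le\frac8h\|C_w\|^2+O(d/h)=O(d/h).$$
Thus $\|R\|_{\rm op}=O(d/h)$ and $\|R\|^2\le\|R\|_{\rm op}\operatorname{tr}R=O(d^2/h)$. Now (14) and (3) give (b).

**Step 5: proof of (c) and (d).** By (b), $|C^*D|=O(1)$. This gives the formula for $m_{\phi^2}$, and (15) gives (d). By (5) and (6),
$$M_{\phi^2}=q\Sigma-2(h+s)S+2C_m-C_{\Sigma^{-1}C^*D}+O(\|D\|),$$
which completes (c). ∎

## 6. The inertia argument

Put $\mu=\sqrt h\,m$.

**Proposition 7.** *There are orthonormal vectors $u,v\in\mathbb R^d$ such that, with $U=uu^{\mathsf T}+vv^{\mathsf T}$,*
$$q\to\tfrac12,\qquad |\mu|\to0,\qquad S=-\tfrac12U+o(1).$$

*Proof.* Consider the space
$$\Omega=\{f\in\mathbb R^X:\ \mathbb Ef=0,\ M_f^\circ=0\}.$$
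It is defined by $\binom{d+1}2$ linear conditions, so $\dim\Omega\ge2$.

For $f\in\Omega$ we have $M_f=\frac2d\langle f,\phi\rangle I$. By (2) and completing the square,
$$2\|f\|^2=(2+\tfrac4d)\langle f,\phi\rangle^2-2h|m_f|^2-4m_f\cdot m_{\phi f}\le(2+\tfrac4d)\langle f,\phi\rangle^2+\tfrac2h|m_{\phi f}|^2 .$$
By the min–max principle, the Gram matrix $\mathcal A$ of the $d+1$ functions
$$\phi,\quad \phi x_1/\sqrt h,\quad\dots,\quad\phi x_d/\sqrt h$$
has two eigenvalues at least $(1+2/d)^{-1}$. By Proposition 6(c),
$$\mathcal A=\begin{pmatrix}q&-2\mu^{\mathsf T}\\-2\mu&-2S\end{pmatrix}+o_{\rm op}(1).$$

Let $\begin{pmatrix}\theta&y^{\mathsf T}\\y&Y\end{pmatrix}$ be the orthogonal projection onto the span of two corresponding eigenvectors. Then $0\le\theta\le1$ and $|y|^2=\theta(1-\theta)$, and $Y$ has eigenvalues $1,1-\theta,0,\dots,0$. Taking the trace against $\mathcal A$ gives
$$2-\tfrac\theta2-o(1)\le(q-\tfrac12)\theta-4\mu\cdot y-2\langle S,Y\rangle.\tag{16}$$
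By Cauchy–Schwarz and Proposition 6(d),
$$(2-\tfrac\theta2)^2\le\tfrac12\big(\tfrac12\theta^2+\tfrac83|y|^2+4\|Y\|^2\big)+o(1)=(2-\tfrac\theta2)^2-\tfrac23\theta(1-\theta)+o(1).$$
So $\theta(1-\theta)\to0$.

Suppose $\theta\to1$ along a subsequence. Since $\mathcal A\succeq0$, its corner entry satisfies $q\ge(1-o(1))\theta$. Proposition 6(d) then forces $q\to1$, $|\mu|\to0$ and $\|S\|\to0$. This contradicts (16).

Hence $\theta\to0$, and $Y=U+o(1)$ for a rank-two orthogonal projection $U$. By (16), $\langle S,U\rangle\le-1+o(1)$. By Proposition 6(d), $\|S\|^2\le\frac12+o(1)$. Therefore
$$\|S+\tfrac12U\|^2=\|S\|^2+\langle S,U\rangle+\tfrac12=o(1).$$
In particular $\|S\|^2\to\frac12$, and Proposition 6(d) gives the other two assertions. ∎

## 7. Excluding the limiting configuration

Put $Z_1=uu^{\mathsf T}$, $Z_2=vv^{\mathsf T}$ and $Z_3=u\odot v$. Define
$$w_i=\Sigma^{-1}C^*Z_i,\qquad \kappa=w_1^{\mathsf T}\Sigma w_2-w_3^{\mathsf T}\Sigma w_3 .$$
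We show that $\kappa\to\frac12$ and that $\kappa\to0$.

### 7.1. A parametrization of $\mathcal K$

We have $\phi^\perp=\phi-\ell_{\Sigma^{-1}m}$. By Propositions 6 and 7, $\|\phi^\perp\|^2\to\frac12$ and
$$M_\eta=\frac{S-C_{\Sigma^{-1}m}}{\|\phi^\perp\|}=-\frac U{\sqrt2}+o(1),\qquad m_{\phi\eta}=\frac{m_{\phi^2}-S\Sigma^{-1}m}{\|\phi^\perp\|}=o(\sqrt h).\tag{17}$$
Identity (2), applied to $\eta$ and a linear function, gives $C^*M_\eta=2\Sigma m_{\phi\eta}-2\langle\eta,\phi\rangle m$. Since $\|C\|_{\rm op}=O(\sqrt h)$, we obtain
$$|C^*M_\eta|=o(\sqrt h),\qquad |C^*U|=o(\sqrt h).\tag{18}$$

Define a linear map $F:\mathbb R^d\to\mathcal K$ by
$$Fu=I/\sqrt d,\qquad Fv=M_\eta,\qquad Fw=PC_w/\sqrt{2h}\quad(w\perp u,v).$$
We have $M_{\phi^2}/h=U+o_{\rm op}(1)$. So (9) gives
$$Fw=C_w/\sqrt{2h}+o(1)\qquad\text{for unit }w\perp u,v.\tag{19}$$
Also $\operatorname{tr}C_w=2m\cdot w$ and $\operatorname{tr}M_\eta=2\langle\eta,\phi\rangle$ are bounded. With Proposition 6(b) and (17)–(19), this shows that $F^*F=I+o_{\rm op}(1)$.

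So $F$ is injective. Since $\dim\mathcal K\le d$, it is onto, and
$$P=F(F^*F)^{-1}F^*.\tag{20}$$

### 7.2. Proof that $\kappa\to\frac12$

Pointwise, $|\widehat{Z_i}|\le\widehat U$. By (7) and (18),
$$w_i^{\mathsf T}\Sigma w_i\le\mathbb E\widehat{Z_i}^2\le\mathbb E\widehat U^2=o(h).\tag{21}$$
By (19) and (21), $F^*Z_i=\langle M_\eta,Z_i\rangle v+o(1)$. Then (20) gives
$$\langle Z_i,PZ_j\rangle=\langle M_\eta,Z_i\rangle\langle M_\eta,Z_j\rangle+o(1).$$
By (17), $\langle M_\eta,Z_i\rangle$ tends to $-1/\sqrt2$ for $i=1,2$, and to $0$ for $i=3$. So (7) yields
$$\mathbb E\widehat{Z_1}\widehat{Z_2}=w_1^{\mathsf T}\Sigma w_2+\tfrac12+o(1),\qquad \mathbb E\widehat{Z_3}^2=w_3^{\mathsf T}\Sigma w_3+1+o(1).$$
Both left sides equal $\mathbb E\ell_u^2\ell_v^2$. Hence $\kappa\to\frac12$.

### 7.3. Proof that $\kappa\to0$

Call a sequence of $d\times d$ matrices *tame* if it has the form $\lambda I+Y$ with $|\lambda|+\|Y\|=O(1)$. We use the following elementary facts.

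- Sums, products and transposes of tame matrices are tame.
- Matrices of bounded rank and bounded operator norm are tame.
- The traceless part of a tame matrix is $O(1)$.
- If $Y=I+o_{\rm op}(1)$ is tame, then so is $Y^{-1}$. Indeed, $Y^{-1}=\lambda^{-1}(I-Y^{-1}Y^\circ)$ with $\lambda=\operatorname{tr}Y/d$.

By Proposition 6(b), $\Sigma$ and $\Sigma^{-1/2}$ are tame. Put $H_w=\Sigma^{-1/2}C_w\Sigma^{-1/2}$.

**Lemma 8.** *The matrices $H_u^2-H_{w_1}$, $\ H_v^2-H_{w_2}$ and $H_uH_v-H_{w_3}$ are tame.*

*Proof.* For functions $f,f'$, let $\Gamma(f,f')$ be the matrix with entries $\langle\Pi(fx_i),\Pi(f'x_j)\rangle$. By Parseval's identity,
$$\Gamma(f,f')=M_{ff'}-m_fm_{f'}^{\mathsf T}-M_f\Sigma^{-1}M_{f'}-m_{f\eta}m_{f'\eta}^{\mathsf T}.\tag{22}$$

Let $w,w'\in\{u,v\}$. By (22), Proposition 6 and (17), $\Gamma(\phi,\phi)/h$ is tame. Since $\|\phi\ell_w\|^2=w^{\mathsf T}M_{\phi^2}w=O(h)$, identity (6) gives
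$$M_{\phi\ell_w}=(m\cdot w)\Sigma+C_{\Sigma^{-1}Sw}+O(\sqrt h)=(m\cdot w)\Sigma+O(\sqrt h).$$
So (22) shows that $\Gamma(\phi,\ell_w)/\sqrt h$ is tame as well.

Define $T_w:\mathbb R^d\to\mathrm{Sym}$ by $T_wz=w\odot z$. Then $C^*T_w=C_w$. Lemma 3 and (9) give
$$C^*PC=C^*C-2\Sigma\,\Gamma(\phi,\phi)\,\Sigma,\qquad C^*PT_w=C_w-\Sigma\,\Gamma(\phi,\ell_w).$$
By (3), $C^*C/h$ is tame. Hence $C^*PC/h$ and $C^*PT_w/\sqrt h$ are tame.

The map $F-PC/\sqrt{2h}$ has rank at most 2 and bounded operator norm. So $F^*F$ and $F^*T_w$ are tame. By (20), $T_w^*PT_{w'}$ is tame. By Lemma 3, so is
$$\Gamma(\ell_w,\ell_{w'})=(w\cdot w')I+w'w^{\mathsf T}-2T_w^*PT_{w'} .$$
By (22), $M_{\ell_w\ell_{w'}}-C_w\Sigma^{-1}C_{w'}$ is therefore tame.

Finally, (6) and the bound $\|\widehat Z^\perp\|\le2\|Z\|$ show that $M_{\widehat{Z_i}}-C_{w_i}$ is tame. Subtract, and multiply on both sides by $\Sigma^{-1/2}$. ∎

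Since $H_u$ and $H_v$ are symmetric, cyclicity of the trace gives
$$\langle H_u^2,H_v^2\rangle=\|H_uH_v\|^2.\tag{23}$$
We now replace the three products in (23) by $H_{w_1},H_{w_2},H_{w_3}$, and estimate the error using
$$\langle Y,Y'\rangle=\langle Y^\circ,Y'^\circ\rangle+\operatorname{tr}Y\operatorname{tr}Y'/d .$$

By (21), $|w_i|=o(\sqrt h)$, so $\|H_{w_i}\|=O(\sqrt h\,|w_i|)=o(h)$. By Lemma 8, the replacement changes each traceless part by $O(1)$. So it changes their inner products by $o(h)$.

The three products have trace $O(h)$, because $\|H_u\|$ and $\|H_v\|$ are $O(\sqrt h)$. Also
$$\operatorname{tr}H_{w_i}=2s^{-1}m\cdot w_i+O(\|D\|\,\|C_{w_i}\|)=O(h).$$
So all the trace terms are $O(h^2/d)=o(h)$. Thus (23) gives
$$\langle H_{w_1},H_{w_2}\rangle-\|H_{w_3}\|^2=o(h).\tag{24}$$

On the other hand, Proposition 6(b) gives $\Sigma=sI+O_{\rm op}(1/h)$ and $C^*C=2hs^2I+O_{\rm op}(1)$. Hence
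$$\langle H_{w_i},H_{w_j}\rangle=\frac{2h}s\,w_i^{\mathsf T}\Sigma w_j+O(|w_i||w_j|)=\frac{2h}s\,w_i^{\mathsf T}\Sigma w_j+o(h).$$
So (24) says that $2h\kappa/s=o(h)$, that is, $\kappa\to0$.

This contradicts Section 7.2. Theorem 2, and with it Theorem 1, is proved. ∎
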